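# A KAM theorem without spectral gaps, with applications to equations of sublinear dispersion on closed analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove a KAM theorem, with reducibility, for normal frequencies of which only a polynomial bound on the counting function is known. The perturbation must be slightly smoothing in spaces whose weight is slightly more than exponential in the frequency. As a consequence, on every closed real-analytic Riemannian manifold, of any dimension, generic nonlinear wave equations whose group velocity decays at least like a suitable power of a logarithm have linearly stable quasi-periodic solutions. The number of frequencies is arbitrary, the nonlinearity is local, and no external parameters are needed. This includes the fractional Klein–Gordon equations of every order below that of the wave equation.*

## 1. Introduction and main results

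Consider the nonlinear wave equation
$$u_{tt}+Lu+(V(q)+m)u+f(q,u)=0,\qquad q\in M,\tag{1.1}$$
where $M$ is a closed Riemannian manifold of dimension $d$ and $L$ is a positive function of the Laplacian. Near a linear oscillation with $n$ excited modes, its Hamiltonian is
$$H=(\omega,y)+\sum_l\Omega_lz_l\bar z_l+P(x,y,z,\bar z).\tag{1.2}$$
To continue the torus $y=z=\bar z=0$ and prove its linear stability, one must control the first and second Melnikov divisors
$$(k,\omega)\pm\Omega_l,\qquad (k,\omega)\pm\Omega_l\pm\Omega_{l'}.\tag{1.3}$$

For $d=1$ the theory goes back to [K, W, C-W, P1, P2]. For $d>1$, quasi-periodic solutions have been constructed on tori [Bo1, Bo2, B-B], on compact homogeneous spaces [B-C-P] and, for a forced equation, on the disk [Di]. Reducible tori have been constructed on tori and spheres [E-K, E-G-K, G-P]. All these works use an explicit description of the spectrum. On a general manifold there is no such description, and the available normal form results concern long but finite times [B-B-G-I].

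Yuan [Y] set the goal of a KAM theorem that uses no algebraic structure of the $\Omega_l$ and still gives a normal form near the torus; see also [L-X]. The normal form stated in [Y] depends on the angles, so it does not give linear stability. We do not use that theorem, and there is one step of its proof that we could not justify. In the arXiv version, the tail estimate (6.28), valid for functions bounded on a strip of width $s$, is applied to a function estimated in (5.45) only on the much narrower strip of width $s'$.

We reach this goal, with a constant-coefficient normal form, when the dispersion is sublinear. The main application is Theorem 3.2. Let $M$ be **any** closed connected real-analytic manifold, let $n\ge1$, put $\Lambda=(1-\Delta)^{1/2}$, and let
$$L=(1-\Delta)^\alpha,\ \ 0<\alpha<1,\qquad\text{or}\qquad L=\frac{1-\Delta}{\log^{2A}(e^{2A}\Lambda)},\ \ A>2n+2.\tag{1.4}$$
Then, for generic $V>0$, generic cubic term of $f$ and almost every $m$, most small linear $n$-tori on the first $n$ modes persist as linearly stable tori of (1.1). To our knowledge these are the first reducible KAM tori for an equation with a local nonlinearity on a general manifold. The case $L=1-\Delta$ itself is not covered: we miss it by the logarithm in (1.4).

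The proof groups the modes into unit windows of the spectrum of $\Lambda$, or of a power of $\Lambda$. An analytic function couples windows $i$ and $j$ with strength $e^{-a|i-j|}$. Since the group velocity tends to zero, two high windows at moderate distance have almost the same frequencies, so $(k,\omega)+\Omega_l-\Omega_{l'}$ is comparable to $(k,\omega)$. Hence only $\exp(CK^\beta)$ modes, with $\beta<1$, can take part in a resonance with $|k|+|i-j|\le K$. For these we impose crude Melnikov conditions that lose derivatives, and pay for the loss with an arbitrarily small part of $a$. The normal form cannot be kept block diagonal, so we also show that its spectral projections stay exponentially localized.

Several ingredients have predecessors.

- Melnikov conditions that lose derivatives, and time averaging for sublinear dispersion, appear in [B-B-H-M]; see also [M, X] and, for three-dimensional traveling water waves over flat tori, [F-M-T].
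- The observation that vanishing gaps make high-frequency divisors harmless is used in [Y-L] for Birkhoff normal forms on tori.
- Product estimates for spectral windows go back to [D-S].
- We take non-diagonal normal forms and scales of weights from [E-K], and the general iteration scheme from [P1].

Section 2 states the KAM theorem and Section 3 gives the applications. Sections 4–7 contain its proof and do not depend on Section 3. The main estimates are in Section 5.

## 2. A KAM theorem

*2.1. Notation.* Fix $n\ge1$, $p\ge1$, $0<\delta<1$ and a sequence $1\le w_1\le w_2\le\cdots\to\infty$. Put $W=\operatorname{diag}(w_l)$. We write $\|\cdot\|$ for the $\ell^2$ norm and the corresponding operator norm, and $|\cdot|$ for the Euclidean norm. The pairings $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ are bilinear. The space $\ell^{a,p}$ has norm $\|z\|_{a,p}=\|W^pe^{aW}z\|$.

For an integer $i\ge1$, let $\Pi_i$ project on the modes with $i\le w_l<i+1$. For vectors and operators put
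$$|v|_a=\sup_ie^{ai}\|\Pi_iv\|,\qquad |B|_a=\sup_{i,j}\ \max(i,j)^\delta e^{a|i-j|}\|\Pi_iB\Pi_j\|.\tag{2.1}$$

In $(\mathbb C/2\pi\mathbb Z)^n\times\mathbb C^n\times\ell^{a,p}\times\ell^{a,p}$ consider the domain
$$D_a(s,r)=\{|\operatorname{Im}x|<s,\ |y|<r^2,\ \|z\|_{a,p}+\|\bar z\|_{a,p}<r\}$$
and the norm
$$|(X,Y,Z,\bar Z)|_{r,a,p}=|X|+r^{-2}|Y|+r^{-1}(\|Z\|_{a,p}+\|\bar Z\|_{a,p}).$$
A Hamiltonian $P$ has vector field $X_P=(\partial_yP,-\partial_xP,\mathrm i\partial_{\bar z}P,-\mathrm i\partial_zP)$, and $\{G,P\}=dG\cdot X_P$. Set
$$\|P\|_{s,r}=\sup_{0\le a\le s}\ \sup_{D_a(s,r)}|X_P|_{r,a,p+\delta}.\tag{2.2}$$
It is understood that $P$ is analytic on $D_0(s,r)$ and that $X_P$ is analytic between the spaces in (2.2). We call $P$ real if it is real when $x,y$ are real and $\bar z$ is the conjugate of $z$.

The parameter $\xi$ ranges over a compact subset $\mathcal O$ of a ball $\{|\xi-\omega^*|\le\rho\}\subset\mathbb R^n$. A star on a norm means its supremum over the parameter set plus $\rho$ times the Lipschitz constant in that norm.

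*2.2. Statement of the theorem.* Fix $0<s\le1$ and $b>0$. Let $\Omega=\operatorname{diag}(\Omega_l)$ and
$$H=N_0+P,\qquad N_0=(\xi,y)+\langle(\Omega+B_0(\xi))z,\bar z\rangle .$$

**Assumption A** (Counting). *There is $D$ such that $\#\{l:w_l\le t\}\le Ct^D$ for $t\ge1$.*

**Assumption B** (Sublinearity). *$\Omega_l=h(w_l)$, where $h\in C^1[1,\infty)$, $h(1)>0$, and for some $A>2n+2$,*
$$c\,t^{-\delta}\le h'(t)\le C\log^{-A}(1+t).\tag{2.3}$$

**Assumption C** (Non-resonance at the centre). *There is $\gamma_*>0$ such that, for every $k\in\mathbb Z^n\setminus\{0\}$, we have $|(k,\omega^*)|\ge\gamma_*|k|^{-n}$ and none of the numbers (1.3) vanishes at $\omega=\omega^*$.*

**Assumption D** (Regularity). *$B_0(\xi)$ is Hermitian, $|B_0|_s^*\le b\rho$, and $P$ is real.*

**Theorem 2.1.** *Under Assumptions A–D there are positive constants $\rho_0,\epsilon_*,\vartheta,C$, independent of $\rho,r,\mathcal O,B_0,P$, with the following property. Suppose that*
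$$\rho\le\rho_0,\qquad \|P\|^*_{s,r}\le\rho\epsilon,\qquad \epsilon\le\epsilon_*.$$
*Then there is a compact set $\mathcal O_\epsilon\subset\mathcal O$ with*
$$\operatorname{Meas}(\mathcal O\setminus\mathcal O_\epsilon)\le C\rho^n|\log\epsilon|^{-\vartheta}.$$
*For $\xi\in\mathcal O_\epsilon$ there is a real analytic symplectic map $\Phi:D_a(s/2,r/2)\to D_a(s,r)$, $0\le a\le s/2$, such that $|\Phi-\mathrm{id}|_{r,a,p}\le\epsilon^{1/2}$ and*
$$H\circ\Phi=\mathrm{const}+(\omega_\infty,y)+\langle(\Omega+B_\infty)z,\bar z\rangle+O(|y|^2+|y|\mathsf z+\mathsf z^3),\tag{2.4}$$
*where $\mathsf z=\|z\|_{0,p}+\|\bar z\|_{0,p}$. The vector $\omega_\infty$ is rationally independent, $B_\infty$ is Hermitian and independent of $x$, and*
$$|\omega_\infty-\xi|^*+|B_\infty-B_0|^*_{s/2}\le C\rho\epsilon.$$
*The torus $\Phi(\mathbb T^n\times\{0\})$ is invariant, with frequency $\omega_\infty$. It is linearly stable: the normal variational flow $e^{\mathrm it(\Omega+B_\infty)}$ is bounded on $\ell^{a,p}$, $0\le a<s/2$, uniformly in $t$.*

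Assumptions A and B impose no structure on the spectrum. Every sequence $0<\Omega_1\le\Omega_2\le\cdots$ with a polynomially bounded counting function has the form $h(w_l)$ with $h(t)=ct/\log^A(e^{2A}t)$. The actual restriction is on the perturbation, through the weight $w_l\asymp\Omega_l\log^A(2+\Omega_l)$ in (2.2). We note for later use that (2.3) gives $ct^{1-\delta}\le h(t)\le Ct$.

## 3. Application to nonlinear partial differential equations

*3.1. The equations and their phase spaces.* Let $M$ be a closed connected real-analytic Riemannian manifold. In (1.1) take
$$L=g(\Lambda^\theta)^2,\quad 0<\theta\le1,\quad g(1)>0,\quad ct^{-1/2}\le g'(t)\le C\log^{-A}(1+t),\tag{3.1}$$
with $g\in C^1[1,\infty)$ and $A>2n+2$.

The first operator in (1.4) corresponds to $\theta=\min(1,2\alpha)$ and $g(t)=t^{\alpha/\theta}$. The second corresponds to $\theta=1$ and $g(t)=t/\log^A(e^{2A}t)$. Another example with $\theta=1$ is $L=1+\sqrt{-\Delta}\tanh\sqrt{-\Delta}$, which gives the dispersion of gravity waves.

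Let $V\ge0$ be analytic and $m>-g(1)^2$. Let $f=\sum_{j\ge2}f_j(q)u^j$ be real analytic near $M\times\{0\}$. Let $e_l$ be a real orthonormal eigenbasis of $L+V$, with nondecreasing eigenvalues $\lambda_l\ge g(1)^2$. Define $w_l$ and $h$ by
$$g(w_l)^2=\lambda_l,\qquad h=(g^2+m)^{1/2}.$$
The linear frequencies are $\Omega_l=h(w_l)$. Since $h'\asymp g'$, Assumption B holds with $\delta=1/2$. By the min-max principle, $w_l$ is at least the $l$-th eigenvalue of $\Lambda^\theta$, so Weyl's law gives Assumption A. Both assumptions survive the removal of finitely many modes.

We use the following theorem of Boutet de Monvel [BdM]; for proofs see [Z, Theorem 7.1] and [Le]. *For small $\kappa>0$, holomorphic extension of $e^{-\kappa\sqrt{-\Delta}}u$ defines an isomorphism from $H^t(M)$ onto the holomorphic functions on the Grauert tube $M_\kappa$ with boundary values in $H^{t+(d-1)/4}(\partial M_\kappa)$.* For $t=d+1$ the latter space is an algebra.

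**Lemma 3.1.** *Identify a function with its coefficients in the basis $(e_l)$. There is $s_0\in(0,1]$ such that, for $\theta p\ge d+3$, the spaces $\ell^{a,p}$ are algebras under pointwise multiplication, uniformly in $0\le a\le s_0$. Moreover $\|f_j\|_{s_0,p}\le C^j$.*

*Proof.* Take $\kappa\le1$ so small that $\|\Lambda^{d+1}e^{2\kappa\Lambda}u\|$ is an algebra norm, which is finite for $V$ and at most $C^j$ for $f_j$. Let $E_i=\mathbf 1_{[i,i+1)}(\Lambda)$. Multiplication by $v\in\operatorname{Ran}E_l$ satisfies
$$\|E_i\,v\,E_j\|\le Cl^{d+1}e^{-2\kappa t}\|v\|,\qquad t=(|i-j|-l)_+.\tag{3.2}$$
For $t=0$ this follows from Sobolev's inequality. For $i>j+l$ it follows from the algebra property, and for $j>i+l$ by taking adjoints.

Put $[u]_a=\|\Lambda^{\theta p}e^{a\Lambda^\theta}u\|$ and $m_i=i^{\theta p}e^{ai^\theta}$, where $0\le a\le\kappa$. If $j\ge l$, then $i\le j+l+t\le2j(1+t)$ and $i^\theta\le j^\theta+l^\theta+t$. Hence
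$$m_i\le Cm_je^{al^\theta}(1+t)^{\theta p}e^{\kappa t}.$$
Schur's test and (3.2) give
$$\Big[E_lv\cdot\sum_{j\ge l}E_ju\Big]_a\le Cl^{d+2}e^{al^\theta}\|E_lv\|\,[u]_a .$$
Sum over $l$ by Cauchy–Schwarz, and treat the terms $j<l$ symmetrically. This proves $[uv]_a\le C[u]_a[v]_a$.

In particular $V$ acts boundedly for the norm $[\cdot]_\kappa$. Since it is symmetric, its blocks between the unit windows of $\Lambda^\theta$ are $O(e^{-\kappa|i-j|})$. Apply Lemma 5.1 with $W=\Lambda^\theta$, $G=g^2$, $B=V$, $\delta=0$, $a=\kappa$ and $\sigma=\kappa/4$; note that $G'\ge c$. It shows that $[\cdot]_a$ and $\|\cdot\|_{a,p}$ are uniformly equivalent for $a\le s_0:=\kappa/2$. ∎

Substitute $u=\Omega^{-1/2}(z+\bar z)/\sqrt2$ and $u_t=\mathrm i\Omega^{1/2}(z-\bar z)/\sqrt2$. Then (1.1) has Hamiltonian
$$H_2+G,\qquad H_2=\langle\Omega z,\bar z\rangle,\qquad G=\int_M\int_0^{u}f(q,v)\,dv\,dq.$$
We have $\partial_zG=\partial_{\bar z}G=\Omega^{-1/2}f(\cdot,u)/\sqrt2$, and $\Omega^{-1/2}$ raises $p$ by $1/4$. By Lemma 3.1,
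$$X_G\ \text{ is analytic from a ball of }(\ell^{a,p})^2\text{ into }(\ell^{a,p+1/2})^2,\ \text{uniformly in }0\le a\le s_0.\tag{3.3}$$

*3.2. Wave equations without external parameters.* Choose distinct indices $l_1,\dots,l_n$. Put $\phi_i=e_{l_i}$, $\omega_i^*=(\lambda_{l_i}+m)^{1/2}$ and
$$\mathcal A_{ij}=\frac{3(2-\delta_{ij})}{4\omega_i^*\omega_j^*}\int_Mf_3\,\phi_i^2\phi_j^2\,dq.$$
The invertibility of $\mathcal A$ does not depend on $m$.

**Theorem 3.2.** *Suppose that $f_2=0$, that $\lambda_{l_1},\dots,\lambda_{l_n}$ are simple, and that $\det\mathcal A\ne0$. Then the following holds for almost every $m>-g(1)^2$ and every $0<\eta<1$. For small $\mu$ there is a compact set $\mathcal C_\mu\subset[\eta\mu,\mu]^n$, whose relative measure tends to $1$ as $\mu\to0$, such that for each $I\in\mathcal C_\mu$ equation (1.1) has a linearly stable invariant $n$-torus. It carries the smooth quasi-periodic solutions*
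$$u=\sum_{i=1}^n\sqrt{2I_i/\omega_i^*}\,\cos(\omega_it+x_i)\,\phi_i(q)+O(\mu^{7/12}),\qquad \omega=\omega^*+\mathcal AI+O(\mu^{7/6}).$$

*Remark.* On every $M$ the hypotheses are open and dense for the uniform topology, first in $V>0$ (for the lowest $n$ eigenvalues) and then in $f_3$.

Indeed, if $e,e'$ are orthonormal in an eigenspace, then $ee'$ and $e^2-e'^2$ do not both vanish identically. An analytic approximation of one of them is a perturbation of $V$ that splits the eigenvalue.

Next, $\det\mathcal A$ is a polynomial in $f_3$, so it suffices to make it nonzero with a sum of point masses in place of $f_3$. A mass at $q_0$ gives a matrix supported and invertible on $S=\{i:\phi_i(q_0)\ne0\}$, because $(2-\delta_{ij})$ is invertible in every size. Choose $q_0$ with $S\neq\emptyset$, give it a large weight, and argue by induction on the complement of $S$.

*Proof of Theorem 3.2.* From now on $\zeta_i=z_{l_i}$ are the tangential variables, while $z$, $w_l$, $\Omega_l$ refer to the remaining modes.

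*Step 1. Choice of $m$.* The functions $(\lambda+m)^{1/2}$ with distinct $\lambda$ are linearly independent, since their branch points differ, and so are their derivatives. By simplicity, each divisor (1.3) with $\omega=\omega^*$ and $k\ne0$ is a nonzero analytic function of $m$. So all of them are nonzero for almost every $m$.

By [K-M], almost every point of an analytic curve in $\mathbb R^{n-1}$ that lies in no affine hyperplane is Diophantine with every exponent greater than $n-1$. Applied to $(\omega_i^*/\omega_1^*)_{i\ge2}$ when $n\ge2$, this completes the verification of Assumption C.

For $0<|k|\le4$ we also need the inequalities (4.2) below, with $\omega=\omega^*$, $\nu_l=\Omega_l$ and some $\sigma,\gamma>0$. Only the divisors $(k,\omega^*)+\Omega_l-\Omega_{l'}$ with $l,l'$ both large are at issue, since the others are nonzero and tend to infinity. Almost every $m$ lies in one of countably many compact intervals on which $\partial_m(k,\omega^*)\ne0$. As $\partial_m\Omega_l\to0$, the subset of such an interval where this divisor is smaller than $(ll')^{-2}$ in modulus has measure $O((ll')^{-2})$. The Borel–Cantelli lemma gives the claim.

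*Step 2. Partial Birkhoff normal form.* Write the quartic part of $G$ as $G'+G''$, where $G'$ has degree at most two in $(z,\bar z)$ and $G''$ has degree at least three. Then $G'$ is a finite sum of monomials $\zeta^{k'}\bar\zeta^{k''}$ multiplied by constant, linear or quadratic forms in $(z,\bar z)$. By (3.3) and the proof of Lemma 4.2, their coefficients have finite norms $|\cdot|_{s_0}$.

Apply Proposition 5.2 with $B=0$, $k=k'-k''$ and a small fixed $\sigma$. We obtain a real quartic $\chi$, whose vector field satisfies (3.3) for $a\le s:=s_0/2$, such that $\{\chi,H_2\}=G'-Z$. Here $Z$ consists of the terms with $k=0$ that are independent of $z,\bar z$ or of type $z\bar z$. Averaging $\frac14\int f_3u^4$ over the tangential angles gives
$$Z=\tfrac12\sum_{i,j}\mathcal A_{ij}|\zeta_i|^2|\zeta_j|^2+\sum_i|\zeta_i|^2\langle B_iz,\bar z\rangle,$$
with $B_i$ Hermitian and $|B_i|_s<\infty$. The time-one map of $\chi$ transforms the Hamiltonian into $H_2+Z+G''+G_5$. By the Lie series, $G_5$ vanishes to order five and satisfies (3.3) for $a\le s$.

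*Step 3. Application of Theorem 2.1.* Put $\zeta_i=\sqrt{I_i+y_i}\,e^{\mathrm ix_i}$ and
$$\xi=\omega^*+\mathcal AI,\qquad B_0=\sum_iI_iB_i,\qquad\rho=C\mu,\qquad r=\mu^{2/3}.$$
The image $\mathcal O$ of $[\eta\mu,\mu]^n$ has measure at least $c\rho^n$, and Assumption D holds with $b$ independent of $\mu$. The perturbation is
$$P=\tfrac12(\mathcal Ay,y)+\sum_iy_i\langle B_iz,\bar z\rangle+G''+G_5 .$$
Since $|\zeta_i|\asymp\mu^{1/2}$ on $D_a(s,r)$,
$$\|P\|_{s,r}\le C(r^2+\mu^{1/2}r+\mu^{5/2}r^{-2})\le C\mu^{7/6}.$$
This bound persists for complex $I$ within $\eta\mu/4$ of the cube. By Cauchy's estimate it holds for $\|P\|^*_{s,r}$ too. Theorem 2.1 with $\epsilon=C\mu^{1/6}$ gives all the assertions. ∎

*3.3. Equations with a multiplier.* With a finite-rank multiplier as in [Y], no genericity is needed. For $v\in[1,2]^n$ put $M_v=\sum_iv_i\langle\cdot,\phi_i\rangle\phi_i$.

**Theorem 3.3.** *Let $V,m,f$ be as in Section 3.1, let $l_1,\dots,l_n$ be any distinct indices, and fix $I\in(0,\infty)^n$. Add the term $M_vu$ to (1.1). For $v$ in a subset of $[1,2]^n$ whose measure tends to $1$ as $\mu\to0$, the linear torus with actions $\mu I$ persists and is linearly stable. The same holds, with $\phi_i$ eigenfunctions of $\Lambda$, for*
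$$\mathrm iu_t+\Lambda^\alpha u+M_vu+\Lambda^{-\eta}\big(|\Lambda^{-\eta}u|^2\Lambda^{-\eta}u\big)=0,\qquad0<\alpha<1,\ \eta>0.\tag{3.4}$$

*Proof.* Use the tangential frequencies as the parameter $\xi$. Almost every point $\omega^*$ satisfies Assumption C. By Vitali's theorem, finitely many balls with such centres and with radii $\rho\le\rho_0(\omega^*)$ cover all but an arbitrarily small part of the parameter set. On each ball take $B_0=0$ and $r^2=c\mu$. By (3.3), $\|P\|^*_{s,r}\le C\mu^{1/2}$. Apply Theorem 2.1 and let $\mu\to0$.

For (3.4), choose $\alpha<\theta\le\min(1,\alpha+2\eta)$ and take $W=\Lambda^\theta$, $h(t)=t^{\alpha/\theta}$, $\delta=1-\alpha/\theta$. By the algebra property of $[\cdot]_a$, the nonlinearity raises $p$ by $2\eta/\theta\ge\delta$. The same argument then applies. ∎

## 4. The linearized equation

*4.1. The normal form and its divisors.* In Sections 4 and 6, $s/2\le s'\le s$ and $0<\sigma\le\min(s/100,\gamma_*/2)$. Constants $c,C$ do not depend on $\sigma$, $\rho$, the radii or the step of the iteration. **The letter $\Gamma$ denotes any quantity of the form $\exp(C\sigma^{-C})$.**

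Let $N=(\omega(\xi),y)+\langle T(\xi)z,\bar z\rangle$ be defined on a compact set $\mathcal O'\subset\mathcal O$, where $T=\Omega+B$, $B$ is Hermitian, and
$$|\omega-\xi|^*\le\rho/4,\qquad|B|^*_{s'}\le(b+1)\rho.\tag{4.1}$$
For small $\rho_0$ we have $|B|_{s'}\le1$ and $\|B\|\le C\rho\le h(1)/2$. The eigenvalues $\nu_1\le\nu_2\le\cdots$ of $T$ satisfy $|\nu_l-\Omega_l|\le\|B\|$.

Put $\tau=2n+1$. For $k\ne0$ consider the conditions
$$\begin{gathered}|(k,\omega)|\ge\frac{\sigma}{|k|^\tau},\qquad|(k,\omega)\pm\nu_l|\ge\frac{\gamma}{|k|^{n+1}l^2},\\ |(k,\omega)\pm\nu_l\pm\nu_{l'}|\ge\frac{\gamma}{|k|^{n+1}(ll')^2}\qquad(l,l'\ge1).\end{gathered}\tag{4.2}$$
Let $\mathcal O_+\subset\mathcal O'$ be the compact set on which they hold for all $k\neq0$ with $\gamma=\rho\sigma$.

**Lemma 4.1.** *If $\rho\le\rho_0$, then $\operatorname{Meas}(\mathcal O'\setminus\mathcal O_+)\le C\sigma\rho^n$.*

*Proof.* Along lines parallel to $k$, the difference quotients of $(k,\omega)$ are at least $3|k|/4$. If $\operatorname{Lip}\varphi\le|k|/2$, Fubini's theorem therefore gives
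$$\operatorname{Meas}\{\xi\in\mathcal O':|(k,\omega)+\varphi|<t\}\le C\rho^{n-1}t/|k|.\tag{4.3}$$

If $4\rho|k|^{n+1}\le\gamma_*$, the first condition in (4.2) follows from Assumption C. Otherwise $\rho^{-1}\le C|k|^{n+1}$, and by (4.3) that condition fails on a set of measure at most $C\sigma\rho^n|k|^{-n-1}$. This is summable in $k$.

For the other conditions we bound $\operatorname{Lip}\nu_l$. We have $h(1)/2\le T\le CW$. Schur's test and the operator monotonicity of $t^\delta$ give
$$\pm(B(\xi')-B(\xi))\le C|\xi'-\xi|W^{-\delta}\le C'|\xi'-\xi|\,T(\xi)^{-\delta}.$$
For small $\rho_0$, the functions $t\pm C'|\xi'-\xi|t^{-\delta}$ are increasing on $[h(1)/2,\infty)$. The min-max principle yields $\operatorname{Lip}\nu_l\le C\Omega_l^{-\delta}$.

Thus (4.3) applies to $\varphi=\pm\nu_l$ and to $\varphi=\pm\nu_l\pm\nu_{l'}$, unless both $|k|$ and the smallest index involved are bounded by a constant. The resulting measures sum to at most $C\rho^{n-1}\gamma=C\sigma\rho^n$.

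In the remaining cases, the divisors (1.3) at $\omega^*$ are nonzero and tend to infinity with the largest index. They are therefore bounded away from zero. The actual divisors differ from them by $O(\rho)$, so (4.2) holds for small $\rho_0$. ∎

*4.2. Splitting the perturbation.* Give $y$ weight two and $z,\bar z$ weight one. A *jet* is a Hamiltonian of weight at most two:
$$R=R^x+(R^y,y)+\langle R^z,z\rangle+\langle R^{\bar z},\bar z\rangle+\langle R^{zz}z,z\rangle+\langle R^{z\bar z}z,\bar z\rangle+\langle R^{\bar z\bar z}\bar z,\bar z\rangle.$$
The coefficients depend on $x$ and $\xi$, and $R^{zz},R^{\bar z\bar z}$ are symmetric. A subscript $k$ denotes a Fourier coefficient in $x$. We ignore the constant $R^x_0$.

**Lemma 4.2.** *If $\|R\|^*_{s',r}\le E$, then for $u,v\in\{z,\bar z\}$,*
$$r^{-2}|R^x_k|^*+|R^y_k|^*+r^{-1}|R^u_k|^*_{s'}+|R^{uv}_k|^*_{s'}\le CEe^{-s'|k|}.\tag{4.4}$$
*Conversely, (4.4) with any $s'\in(\sigma,1]$ implies $\|R\|^*_{s'-\sigma,r}\le C\sigma^{-C}E$.*

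*Proof.* By Lemma A.2(i) each weight can be treated separately. Analyticity in $x$ gives the factor $e^{-s'|k|}$, and the first three bounds are then read off from $X_R$.

The $z$ and $\bar z$ components of $X_R$ show that $R_k^{uv}$ and its transpose both map $\ell^{s',p}$ to $\ell^{s',p+\delta}$ with norm at most $CEe^{-s'|k|}$. For $i\ge j$ this gives
$$\|\Pi_iR_k^{uv}\Pi_j\|\le CEe^{-s'|k|}\,i^{-\delta}e^{-s'(i-j)}.$$
The transpose gives the case $i\le j$.

Conversely, let $|B|_{s'}\le1$ and $0\le a\le s'-\sigma$. As maps from $\ell^{a,p}$ to $\ell^{a,p+\delta}$, the blocks of $B$ and of its transpose have norm at most $C(1+|i-j|)^pe^{-\sigma|i-j|}$. Apply Schur's test and sum over $k$. Vectors are treated in the same way. All these estimates are linear in $R$, so they apply to difference quotients in $\xi$. ∎

*4.3. The homological equations.* Put $[R]=(R^y_0,y)+\langle R_0^{z\bar z}z,\bar z\rangle$. For real $R$, the operator $R_0^{z\bar z}$ is Hermitian. We look for a jet $F$ with $[F]=0$ and
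$$\{F,N\}=R-[R].\tag{4.5}$$
Write $\varkappa=(k,\omega)$, and let $\bar T$ be the transpose of $T$. Then (4.5) consists of $\mathrm i\varkappa F_k^{x}=R_k^{x}$ and $\mathrm i\varkappa F_k^{y}=R_k^{y}$ for $k\ne0$, together with
$$\mathrm i(\varkappa+\bar T)F^z_k=R_k^z,\qquad \mathrm i(\varkappa-T)F_k^{\bar z}=R_k^{\bar z},\tag{4.6}$$
$$\mathrm i(\varkappa F_k^{zz}+\bar TF_k^{zz}+F_k^{zz}T)=R_k^{zz},\qquad\mathrm i(\varkappa F_k^{\bar z\bar z}-TF_k^{\bar z\bar z}-F_k^{\bar z\bar z}\bar T)=R_k^{\bar z\bar z},\tag{4.7}$$
$$\mathrm i(\varkappa F_k^{z\bar z}-TF_k^{z\bar z}+F_k^{z\bar z}T)=R_k^{z\bar z}\qquad(k\ne0).\tag{4.8}$$

**Proposition 4.3.** *For a real jet $R$, equation (4.5) has a real solution on $\mathcal O_+$ with*
$$\|F\|^*_{s'-12\sigma,r}\le\Gamma\rho^{-1}\|R\|^*_{s',r}.$$

The proof occupies the next section.

## 5. Solution of (4.6)–(4.8)

We first localize the spectral projections of the normal form, by a weighted argument in the spirit of [C-T]. In this lemma we allow $\delta=0$ in (2.1).

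**Lemma 5.1.** *Let $0\le\delta<1$ and $0<\sigma<a\le1$. Let $G\in C^1[1,\infty)$ satisfy $G'(t)\ge ct^{-\delta}$, and let $B$ be Hermitian with $|B|_a\le b'$. Let $Q_j$ be the spectral projection of $T=G(W)+B$ on $[G(j),G(j+1))$ for $j\ge2$, and on $(-\infty,G(2))$ for $j=1$. Then*
$$\|\Pi_iQ_j\|\le\Gamma e^{-(a-\sigma)|i-j|},\tag{5.1}$$
*where the constants in $\Gamma$ depend only on $c,b',\delta$. Consequently $\|z\|_{a',p}^2$ is equivalent to $\sum_jj^{2p}e^{2a'j}\|Q_jz\|^2$, uniformly for $0\le a'\le a-2\sigma$.*

*Proof.* Fix $j$ and regard $X_i=\Pi_iQ_j$ as a map from $\operatorname{Ran}Q_j$ to $\operatorname{Ran}\Pi_i$. It satisfies
$$G(W)X_i-X_iT=-\sum_{i'}(\Pi_iB\Pi_{i'})X_{i'}.$$
Let $L_0\ge1$ be an integer and $|i-j|>L_0$. The spectra of $G(W)|_{\operatorname{Ran}\Pi_i}$ and $T|_{\operatorname{Ran}Q_j}$ lie in intervals at distance at least
$$cL_0(i+L_0+1)^{-\delta}\ge\tfrac c3L_0^{1-\delta}i^{-\delta}.$$
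The factor $i^{-\delta}$ is compensated by the weight in (2.1). Lemma A.1 gives
$$\|X_i\|\le\frac{3b'}{c}L_0^{\delta-1}\sum_{i'}e^{-a|i-i'|}\|X_{i'}\|.\tag{5.2}$$

Choose the least $L_0$ with $9b'L_0^{\delta-1}\le c\sigma/2$, so that $L_0\le C\sigma^{-1/(1-\delta)}$. For $t\ge1$ put
$$m_i=\min(e^{(a-\sigma)|i-j|},t),\qquad S=\sup_im_i\|X_i\|<\infty.$$
We have $m_i\le e^{(a-\sigma)|i-i'|}m_{i'}$ and $\sum_{i'}e^{-\sigma|i-i'|}\le3/\sigma$. So (5.2) gives $m_i\|X_i\|\le S/2$ for $|i-j|>L_0$. For the other $i$ we have $m_i\|X_i\|\le e^{L_0}$. Hence $S\le e^{L_0}$, and letting $t\to\infty$ proves (5.1). The equivalence of norms follows by Schur's test. ∎

**Proposition 5.2.** *Let $T=\Omega+B$, with $B$ Hermitian, $|B|_a\le1$ and $\|B\|\le h(1)/2$. Let $|\omega|\le|\omega^*|+1$, $0<\gamma\le1$ and $5\sigma<a'\le a\le1$. Fix $k\in\mathbb Z^n$, and assume (4.2) for this $k$ if $k\ne0$. Then each of the equations (4.6)–(4.8) has a unique bounded solution, and*
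$$|F_k|_{a'-5\sigma}\le\Gamma\gamma^{-1}e^{\sigma|k|}|R_k|_{a'}.\tag{5.3}$$

*Proof.* Uniqueness holds because all divisors are nonzero. We treat the operator equations first and omit the subscript $k$.

*Step 1. Change of windows.* Let $T_1,T_2\in\{T,\bar T\}$ be the operators on the left and on the right of $F$. They have the same eigenvalues. Let $Q_i^1,Q_j^2$ be their projections from Lemma 5.1, with $G=h$. Define $|R|'_a$ as in (2.1), using the blocks $R_{ij}=Q^1_iRQ^2_j$.

Insert $\sum\Pi_{i'}=\sum\Pi_{j'}=\mathrm{Id}$ on the two sides of $R$. Use (5.1), the triangle inequality, and
$$\max(i,j)\le\max(i',j')(1+|i-i'|)(1+|j-j'|).$$
This gives the first of the inequalities
$$|R|'_{t-2\sigma}\le\Gamma|R|_t,\qquad|R|_{t-2\sigma}\le\Gamma|R|'_t\qquad(2\sigma\le t\le a).\tag{5.4}$$
The second follows by exchanging the two families of projections.

The equation now splits into finite-dimensional equations for the blocks $F_{ij}$. Put
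$$K=|k|+|i-j|+1,\qquad i_0=\min(i,j),\qquad J=\exp\big(C_0(K^{\tau+1}/\sigma)^{1/A}\big),$$
where $C_0$ is a large constant.

*Step 2. High windows: $i_0\ge J$.* The spectra of $T_1$ and $T_2$ on the two windows lie in $[h(i_0),h(i_0+|i-j|+1)]$. By (2.3), this interval has length at most
$$CK\log^{-A}J=CC_0^{-A}\sigma K^{-\tau}\le\tfrac12\sigma K^{-\tau}.$$
Subtracting its midpoint from $T_1$ and $T_2$ shows that the map $X\mapsto T_1X-XT_2$ has norm at most this length. In (4.8) we have $|\varkappa|\ge\sigma K^{-\tau}$, so a Neumann series gives
$$\|F_{ij}\|\le2\sigma^{-1}K^\tau\|R_{ij}\|.$$
In (4.7), $h(i_0)\ge cJ^{1-\delta}\ge|\varkappa|+1$ if $C_0$ is large, and Lemma A.1 gives $\|F_{ij}\|\le\|R_{ij}\|$. Neither bound involves the dimensions of the blocks.

*Step 3. Low windows: $i_0<J$.* Every eigenvalue $\nu_l$ in these windows is at most $h(J+K)\le C(J+K)$. On the other hand $\nu_l\ge h(w_l)/2\ge cw_l^{1-\delta}$. Assumption A gives
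$$l\le l_*:=C(J+K)^{D/(1-\delta)}.$$
Solve the equation entry by entry in eigenbases. By (4.2), all divisors are at least $c\gamma K^{-n-1}l_*^{-4}$ in modulus. This is also true for $k=0$ in (4.7), where $\nu_l+\nu_{l'}\ge h(1)$. Passing through the Hilbert–Schmidt norm, we get
$$\|F_{ij}\|\le C\gamma^{-1}K^{n+1}l_*^{9/2}\|R_{ij}\|.$$

*Step 4. Conclusion.* Put $\beta=(\tau+1)/A$. The assumption $A>2n+2$ says that $\beta<1$. In both regimes,
$$\|F_{ij}\|\le\gamma^{-1}\exp(C\sigma^{-1}K^\beta)\|R_{ij}\|\le\Gamma\gamma^{-1}e^{\sigma K}\|R_{ij}\|,$$
because $\sup_{K\ge0}(C\sigma^{-1}K^\beta-\sigma K)\le C\sigma^{-C}$. Hence
$$|F|'_{a'-3\sigma}\le\Gamma\gamma^{-1}e^{\sigma|k|}|R|'_{a'-2\sigma},$$
and (5.4) gives (5.3).

For (4.6), the inequalities (5.4) hold for vectors by the same argument. A divisor $\varkappa\pm\nu_l$ has modulus at least $1$ unless $l\le C(1+|k|)^{D/(1-\delta)}$. So all divisors are at least $c\gamma(1+|k|)^{-C}$ in modulus, and (5.3) follows. ∎

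*Proof of Proposition 4.3.* Apply Proposition 5.2 with $a=a'=s'$ and $\gamma=\rho\sigma$. To estimate the Lipschitz constant, write any of the equations as $\mathcal L(\xi)F_k(\xi)=R_k(\xi)$. Then
$$\mathcal L(\xi)\big(F_k(\xi)-F_k(\xi')\big)=R_k(\xi)-R_k(\xi')-\big(\mathcal L(\xi)-\mathcal L(\xi')\big)F_k(\xi').$$
Directly from (2.1), $|BF|_{t-\sigma}\le C\sigma^{-1}|B|_t|F|_t$, and likewise for $FB$. By (4.1), the norm $|\cdot|_{s'-6\sigma}$ of the last term is therefore at most
$$C\sigma^{-1}(1+|k|)\,|\xi-\xi'|\,|F_k(\xi')|_{s'-5\sigma}.$$
Apply (5.3) again, with $a'=s'-6\sigma$. Since $\rho/\gamma=\sigma^{-1}$, we obtain
$$|F_k|^*_{s'-11\sigma}\le\Gamma\rho^{-1}e^{3\sigma|k|}|R_k|^*_{s'}.$$
The same bound for $F_k^x$ and $F_k^y$ follows from the first condition in (4.2). Lemma 4.2 gives the stated estimate.

The equations hold on finite sums of eigenvectors, hence by density on the domain of $T$, which contains $\ell^{0,p}$. Reality of $F$ and symmetry of $F^{zz},F^{\bar z\bar z}$ follow from uniqueness. ∎

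## 6. Symplectic change of variables

*6.1. The transformation.* Let $N$ satisfy (4.1), and let $P$ be real with $\|P\|^*_{s',r'}\le\rho\varepsilon$. Choose
$$\sigma=|\log\varepsilon|^{-\vartheta}.$$
The quantities $\Gamma$ in this section are at most $\exp(C_1\sigma^{-C_1})$, with $C_1$ independent of $\vartheta$. We fix $\vartheta=1/(2C_1)$. For small $\varepsilon$,
$$\Gamma\le\exp(C_1|\log\varepsilon|^{1/2})\le\varepsilon^{-1/30}.\tag{6.1}$$

Let $R$ be the part of $P$ of weight at most two, and let $F$ solve (4.5). By Lemma A.2(i) and Proposition 4.3,
$$\|R\|^*_{s',r'}\le3\rho\varepsilon,\qquad\|F\|^*_{s'-12\sigma,r'}\le\Gamma\varepsilon.\tag{6.2}$$
Let $X_F^t$ be the flow of $F$. Since $p\ge1$ and $h(t)\le Ct$, the function $N$ is analytic on $D_0(s',r')$. Taylor's formula and (4.5) give, up to a constant,
$$(N+P)\circ X_F^1=N_++P_+,\qquad N_+=N+[R],$$
$$P_+=\int_0^1\{(1-t)[R]+tR,F\}\circ X_F^t\,dt+(P-R)\circ X_F^1.$$
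By Lemma 4.2, the new normal form satisfies
$$|\omega_+-\omega|^*+|B_+-B|^*_{s'}\le C\rho\varepsilon.\tag{6.3}$$

*6.2. The new error term.* Put $\eta=\varepsilon^{1/5}$. In the norm $\|\cdot\|^*_{s'-12\sigma,\eta r'}$, Lemma A.2(i) gives
$$\|R\|+\|[R]\|\le C\eta^{-2}\rho\varepsilon,\qquad\|F\|\le\Gamma\eta^{-2}\varepsilon\ll\sigma,\qquad\|P-R\|\le C\eta\rho\varepsilon.$$
Put $s_+=s'-14\sigma$ and $r_+=(1-\sigma)^2\eta r'$. Lemma A.2(ii), (iii) and (6.1) yield
$$\|P_+\|^*_{s_+,r_+}\le\Gamma\rho\max(\eta^{-4}\varepsilon^2,\eta\varepsilon)=\Gamma\rho\varepsilon^{6/5}\le\rho\varepsilon^{7/6}.\tag{6.4}$$

## 7. Iterative lemma and proof of the theorem

*7.1. Iterative constants.* Starting from $s_0=s$ and $r_0=r$, define
$$\epsilon_j=\epsilon^{(7/6)^j},\quad\sigma_j=|\log\epsilon_j|^{-\vartheta},\quad s_{j+1}=s_j-14\sigma_j,\quad r_{j+1}=(1-\sigma_j)^2\epsilon_j^{1/5}r_j.$$
Then $\sum\sigma_j\le C|\log\epsilon|^{-\vartheta}$ and $\sum\epsilon_j\le2\epsilon$. For small $\epsilon_*$, all $s_j$ exceed $s/2$.

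*7.2.* **Iterative Lemma.** *There are compact sets $\mathcal O=\mathcal O_0\supset\mathcal O_1\supset\cdots$ and real Hamiltonians $H_j=N_j+P_j$ on $\mathcal O_j$, where $H_0=H$ and $N_j=(\omega_j,y)+\langle(\Omega+B_j)z,\bar z\rangle$, such that:*

1. $\|P_j\|^*_{s_j,r_j}\le\rho\epsilon_j$;
2. $|\omega_{j+1}-\omega_j|^*+|B_{j+1}-B_j|^*_{s_j}\le C\rho\epsilon_j$;
3. $\operatorname{Meas}(\mathcal O_j\setminus\mathcal O_{j+1})\le C\sigma_j\rho^n$;
4. $H_{j+1}=H_j\circ X^1_{F_j}$ *up to a constant, where $F_j$ is a jet with* $\|F_j\|^*_{s_j-12\sigma_j,r_j}\le\epsilon_j^{29/30}$.

*Proof.* Suppose $H_0,\dots,H_j$ have been constructed. Summing (2) over the previous steps shows that $N_j$ satisfies (4.1) with $s'=s_j$, if $\epsilon_*$ is small. Apply Section 6 with $r'=r_j$ and $\varepsilon=\epsilon_j$, and put $\mathcal O_{j+1}=\mathcal O_+$. The four assertions are (6.4), (6.3), Lemma 4.1 and (6.2), respectively. ∎

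*7.3. Proof of Theorem 2.1.* Put $\mathcal O_\epsilon=\bigcap\mathcal O_j$. Its measure is estimated by (3). By (2), the limits $\omega_\infty$ and $B_\infty$ exist and satisfy the stated bounds. For $k\ne0$ and large $j$,
$$|(k,\omega_\infty)|\ge\sigma_j|k|^{-\tau}-C|k|\epsilon_j>0.$$

Although $r_j\to0$, the transformations converge on a fixed domain. Put $\tilde r_j=r\prod_{i<j}(1-\sigma_i)\ge\max(r/2,r_j)$. Since $F_j$ has weight at most two, Lemma A.2(i) gives
$$\|F_j\|_{s_j-12\sigma_j,\tilde r_j}\le3\epsilon_j^{29/30}.$$
By Lemma A.2(iii), $X^1_{F_j}$ maps $D_a(s_{j+1},\tilde r_{j+1})$ into $D_a(s_j,\tilde r_j)$ for $a\le s/2$. It is $\epsilon_j^{3/4}$-close to the identity in $C^1$, for the norm $|\cdot|_{r,a,p}$.

The compositions $\Psi_j=X^1_{F_0}\circ\cdots\circ X^1_{F_{j-1}}$ therefore have derivatives bounded by $2$ and converge uniformly on $D_a(s/2,r/2)$. Their limit $\Phi$ is real, analytic, symplectic and $\epsilon^{1/2}$-close to the identity in $C^1$.

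The analytic functions $H\circ\Psi_j$ converge uniformly to $H\circ\Phi$, so their jets converge. Up to a constant, the jet of $H\circ\Psi_j$ is $N_j+R_j$, where $R_j$ is the jet of $P_j$. By (1) and Lemma A.2(i), $\|R_j\|_{s/2,r}\le C\rho\epsilon_j\to0$. This proves (2.4).

The normal components of $\Phi(x,0,0,0)$ lie in $\ell^{s/2,p}\subset\ell^{0,p+1}$. So on this torus $X_H$ takes values in the phase space with $a=0$. As $D\Phi$ is symplectic and invertible, (2.4) gives $X_H\circ\Phi=D\Phi\cdot(\omega_\infty,0,0,0)$ there, which is the invariance. Finally, $e^{\mathrm it(\Omega+B_\infty)}$ preserves each $\|Q_jz\|$, so linear stability follows from Lemma 5.1. ∎

## Appendix A. Technical lemmas

**Lemma A.1.** *Let $S_1,S_2$ be Hermitian matrices whose spectra lie in two intervals at distance $t>0$. Then $S_1X-XS_2=R$ has a unique solution, and $\|X\|\le\|R\|/t$.*

*Proof.* After a common shift and possibly a change of sign, $S_1\ge t$ and $S_2\le0$. Then $X=\int_0^\infty e^{-uS_1}Re^{uS_2}\,du$. ∎

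The next estimates are standard; compare [P1].

**Lemma A.2.** *Let $0<\sigma<s\le1$ and $\sigma\le1/2$.*

*(i) The component $P_{(j)}$ of weight $j$ of $P$ satisfies, for every $\eta>0$,*
$$\|P_{(j)}\|^*_{s,\eta r}=\eta^{j-2}\|P_{(j)}\|^*_{s,r}\le\eta^{j-2}\|P\|^*_{s,r}.$$

*(ii)* $\|\{G,F\}\|^*_{s-\sigma,(1-\sigma)r}\le C\sigma^{-1}\|G\|^*_{s,r}\|F\|^*_{s,r}$.

*(iii) If $\|F\|^*_{s,r}\le c\sigma$, then for $|t|\le1$ and $a\le s$ the flow $X^t_F$ maps $D_a(s-\sigma,(1-\sigma)r)$ into $D_a(s,r)$. It is $C\sigma^{-1}\|F\|_{s,r}$-close to the identity in $C^1$, and*
$$\|G\circ X_F^t\|^*_{s-\sigma,(1-\sigma)r}\le C\|G\|^*_{s,r}.$$

*Proof.* (i) For $|t|=1$, the Hamiltonian $P(x,t^2y,tz,t\bar z)$ has the same norm as $P$. Apply Cauchy's formula in $t$. The equality is homogeneity.

(ii) Up to sign, $X_{\{G,F\}}=DX_G\,X_F-DX_F\,X_G$. The smaller domain lies at $|\cdot|_{r,a,p}$-distance at least $c\sigma$ from the boundary of the larger one, and $|\cdot|_{r,a,p}\le|\cdot|_{r,a,p+\delta}$. Apply Cauchy's estimate for each $a$. Bilinearity gives the Lipschitz part.

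(iii) The assertions on the flow follow from its integral equation and Cauchy's estimate. Applying (ii) $j$ times, with loss $\sigma/j$ each time, bounds the $j$-th iterated bracket of $G$ with $F$ by $C(Cj\sigma^{-1}\|F\|^*_{s,r})^j\|G\|^*_{s,r}$. Since $j^j\le e^jj!$, the Lie series for $G\circ X_F^t$ converges with the stated bound. ∎
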